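\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{A Sharp Smoothness Threshold for Recovering\\ a Log-normal Slowness from Travel Times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

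\begin{abstract}
We study whether first-arrival travel times between boundary points determine a log-normal slowness whose logarithm has Mat\'ern-type smoothness $\nu$. In every dimension $d\ge2$, the answer changes at $\nu=3/2$. For $\nu<3/2$, almost surely, all first-arrival rays cross each compact subset of the domain along finitely many curves. The slowness can then be altered near almost every point without changing any travel time, and the posterior is inconsistent with probability one, however small the prior variance is. For $\nu>3/2$, in a uniformly convex domain with a homogeneous background, the posterior is consistent with a positive probability that tends to one as the variance tends to zero. The main step is a proof, without planarity, that nearby geodesics of the random slowness merge when $\nu<3/2$.
\end{abstract}

\section{Introduction}
We consider the inference of a log-normal slowness in the eikonal equation from noisy travel times. Our question is whether the posterior concentrates on the true slowness as the number of observations grows.

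Yeo and Hoang \cite{YH} prove that the posterior for finitely many observations exists, is stable in the data, and can be sampled by a multilevel Markov chain Monte Carlo method. Their evidence that it recovers the slowness is numerical. The known recovery theorems assume smoothness and a geometric condition. Mukhometov and Romanov \cite{MR} and Croke \cite{Croke} prove uniqueness in a conformal class of simple metrics. Stefanov, Uhlmann and Vasy \cite{SUV} replace simplicity by a convex foliation. Tarikere and Zhou \cite{TZ} prove consistency, with a rate, for a prior restricted to simple $C^3$ metrics. In the other direction, it is classical that all rays avoid a sufficiently slow inclusion, but a prior of small variance rarely produces one. These results do not decide what happens for a typical realization of a rough prior. Examples are the exponential covariance ($\nu=1/2$), the Whittle covariance ($\nu=1$), and the von K\'arm\'an media used to model the Earth \cite{SFM}.

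We show that there is a threshold at $\nu=3/2$. Below it, recovery fails almost surely and almost everywhere: even if every boundary point is both a source and a receiver, only finitely many curves in each compact subset of the domain carry rays. Above it, recovery holds whenever the data satisfy two explicit conditions, and these are likely when the variance is small. This includes $3/2<\nu\le2$, where the ray equation does not have Lipschitz coefficients.

The value $3/2$ has a simple explanation. Fluctuations of wavelength $r$ change the travel time along a ray of length $\ell$ by about $\sqrt\ell\,r^{\nu+1/2}$. Moving the ray sideways by $r$ costs about $r^2/\ell$. The two effects balance at $\ell=r^{1-2\nu/3}$, which tends to zero with $r$ exactly when $\nu<3/2$.

The negative result follows from strong confluence: a geodesic close enough to a given one contains it, except near its ends. This is known for the Brownian map \cite{MQ} and for Liouville quantum gravity \cite{BK} (see also \cite{GM}). Both models are planar. Ding, Gwynne and Zhuang \cite[Problem 7.5]{DGZ} ask about confluence in higher dimensions for log-correlated fields, which we do not treat. For lattice first-passage percolation, Dembin, Elboim and Peled \cite{DEP} show that geodesics which remain close for a long time must meet, and use planarity to keep them close. Proposition \ref{prop:detour} adapts their argument. In the continuum it only gives a near contact. We combine it with a stability estimate valid for all geodesics at once (Proposition \ref{prop:stable}), which turns near contacts into closeness at a smaller scale. This replaces planarity and allows us to iterate over infinitely many scales.

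Both regimes use the averaging of fine scales along the trajectories of coarser ones. Averaging along curves is developed by Catellier and Gubinelli \cite{CG}. Colombo, Hess-Childs and Rowan \cite{CHR} use multiscale cancellations to prove well-posedness for random velocity fields above the H\"older exponent $1/2$, and Proposition \ref{prop:flow} is a counterpart for the ray equation. Given that proposition, uniqueness follows from the integral geometric argument in \cite{Croke}.

Section \ref{sec:setup} formulates the problem and states the two main theorems. Section \ref{sec:trunc} estimates the rays of the truncated slowness. Sections \ref{sec:smooth} and \ref{sec:rough} treat $\nu>3/2$ and $\nu<3/2$, and Section \ref{sec:failure} deduces the failure of recovery. Two appendices contain Gaussian estimates and a uniqueness lemma. The positive constants $c$ and $C$ may differ from line to line.

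\section{The Bayesian inverse problem and its large data limit}\label{sec:setup}
\subsection{Formulation of the problem}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded connected Lipschitz domain. The slowness is
\[
s=e^{\phi},\qquad \phi=\bar s+\kappa\sum_{i=1}^\infty u_i\psi_i ,
\]
where $\kappa>0$ and the $u_i$ are independent standard normal variables. The functions $\bar s$ and $\psi_i$ are smooth on $\R^d$ and supported in a fixed ball $B_0\supset\bar\Omega$. For $\nu>0$ we put
\[
\alpha=\nu+d/2,\qquad H=\nu+1/2,\qquad r_j=2^{-j}.
\]
The following assumption is in force throughout, and $|a|$ denotes the $\ell^2$ norm.

\begin{ass}\label{ass}
There are a partition $\N=\bigcup_{j\ge0}I_j$ and a linear map $a:C_c^\infty(\Omega)\to\ell^2$ with $f=\sum_ia_i(f)\psi_i$, such that for every integer $m\ge0$,
\begin{align}
\Big\|\sum_{i\in I_j}b_i\psi_i\Big\|_{H^m(\R^d)}&\le C_m\,r_j^{\alpha-m}|b|\qquad(b\in\ell^2),\label{eq:bern}\\
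\big|(a_i(f))_{i\in I_j}\big|&\le C_m\,r_j^{m-\alpha}\|f\|_{H^m(\R^d)} .\label{eq:jack}
\end{align}
\end{ass}

This holds for every stationary field with spectral density comparable to $(1+|\omega|)^{-2\alpha}$, in particular for the Mat\'ern field of smoothness $\nu$. It also holds for Fourier and sine series with coefficients comparable to $(1+|\omega|)^{-\alpha}$ on an open box containing $\bar\Omega$. In both cases, group the frequencies $\omega$ into dyadic shells, multiply by a cutoff equal to one near $\bar\Omega$, and use Plancherel's theorem.

The travel time of a Lipschitz path $\xi$ is $\TT(\xi)=\int_\xi s$, the integral being taken in arclength. Let $T(a,b)$ be the minimum of $\TT$ over paths in $\bar\Omega$ from $a$ to $b$. This is the variational solution of the eikonal equation with source $a$ and the Soner boundary condition \cite{DES}, as used in \cite{YH}.

Let $\Gamma\subset\bar\Omega$ be a nonempty closed set of stations, for example $\partial\Omega$ together with finitely many interior points. A \emph{first-arrival ray} is a minimizer for $T(a,b)$ with $a,b\in\Gamma$. The \emph{complete data} are $\DD=T|_{\Gamma\times\Gamma}$. We observe
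\[
\big(a_k,\ b_k,\ T(a_k,b_k)+\vartheta_k\big),\qquad k=1,\dots,N.
\]
The pairs $(a_k,b_k)$ are i.i.d.\ with full support in $\Gamma\times\Gamma$, the $\vartheta_k$ are i.i.d.\ centred Gaussian, and the pairs, the noise and $u$ are independent. Let $\Pi_N$ be the posterior law of $s$ on $C(\bar\Omega)$, and let $\Pi_\infty$ be its conditional law given $\DD$.

By the law of large numbers, the infinite sequence of observations determines $\DD$. Given $\DD$, that sequence is independent of $s$. Martingale convergence therefore gives $\Pi_N\to\Pi_\infty$ weakly, almost surely. The posterior is \emph{consistent} if $\Pi_\infty$ is the point mass at the realization $s$ that generated the data.

\subsection{Main results}
\begin{thm}\label{thm:rough}
Let $0<\nu<3/2$, and let $\kappa$, $\bar s$ and $\Gamma$ be arbitrary. The following hold almost surely.
\begin{itemize}
\item[(a)] For every compact $K\subset\Omega\setminus\Gamma$ there are finitely many first-arrival rays $\xi_1,\dots,\xi_m$ such that every first-arrival ray $\xi$ satisfies $\xi\cap K\subset\xi_1\cup\dots\cup\xi_m$.
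\item[(b)] The set $O$ of points of $\Omega\setminus\Gamma$ lying on no first-arrival ray is open and has full measure in $\Omega\setminus\Gamma$. For every compact $K\subset O$ there is $c>0$ such that $se^f$ and $s$ have the same complete data for all continuous $f\ge-c$ supported in $K$.
\end{itemize}
Moreover, for every ball $B\subset\Omega\setminus\Gamma$:
\begin{itemize}
\item[(c)] Almost surely, the law of $\int_Bs$ under $\Pi_\infty$ has no atoms. Thus the posterior is inconsistent with probability one. Further,
\[
\lim_{c\to0}\ \sup_{N,\hat m}\ \PP\Big(\Big|\hat m-\int_Bs\Big|\le c\Big)=0,
\]
where $\hat m$ ranges over all estimators based on $N$ observations.
\end{itemize}
\end{thm}

For smooth $\Omega$ and $\Gamma=\partial\Omega$, call the data \emph{simple} if
\begin{itemize}
\item[(S1)] $T(a,b)<T(a,x)+T(x,b)$ for all distinct $a,x,b\in\partial\Omega$;
\item[(S2)] for each $b\in\partial\Omega$, the restriction of $T(\cdot,b)$ to $\partial\Omega\setminus\{b\}$ is differentiable.
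\end{itemize}

\begin{thm}\label{thm:smooth}
Let $\nu>3/2$ and $\Gamma=\partial\Omega$. Suppose that $\Omega=\{\varrho<0\}$ for a smooth function $\varrho$ on $\R^d$ with positive definite Hessian.
\begin{itemize}
\item[(a)] There is a set of probability one in which any two realizations with the same simple data coincide on $\bar\Omega$. The posterior is almost surely consistent on the event that the data are simple.
\item[(b)] Suppose that $\|\bar s\|_{C^2}$ is sufficiently small, for example $\bar s=0$. Then the data are simple with positive probability for every $\kappa$, and with probability at least $1-C_p\kappa^p$ for every $p\ge1$.
\end{itemize}
\end{thm}

\begin{remark}
Take a ball and $\bar s=0$. The probability of consistency is zero for all $\kappa$ if $\nu<3/2$, and tends to one as $\kappa\to0$ if $\nu>3/2$. We do not settle $\nu=3/2$. Both theorems concern a true slowness drawn from the prior, and Theorem \ref{thm:smooth} gives no contraction rate.
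\end{remark}

\section{Rays of the truncated slowness}\label{sec:trunc}
Let $D(x,y)$ be the minimum of $\TT$ over all paths in $\R^d$ from $x$ to $y$. We call the minimizers \emph{geodesics}. Near each of its points in $\Omega$, a first-arrival ray is a geodesic. This section uses only \eqref{eq:bern}.

Put $\phi_j=\kappa\sum_{i\in I_j}u_i\psi_i$ and $S=\|\bar s\|_\infty+\sum_j\|\phi_j\|_\infty$. For real $n\ge0$, let
\[
\phi_{<n}=\bar s+\sum_{j<\lfloor n\rfloor}\phi_j+(n-\lfloor n\rfloor)\phi_{\lfloor n\rfloor},
\]
and let $D_n$ be the corresponding distance. In Euclidean arclength, its geodesics solve
\begin{equation}\label{eq:ray}
\dot x=v,\qquad \dot v=P(v)\nabla\phi_{<n}(x),\qquad P(v)=I-v\otimes v .
\end{equation}
We write $(x^n(t;q),v^n(t;q))$ for the trajectory starting at $q\in\R^d\times\Sph$.

Fix $\mu\in(0,\nu)$ and put $\bar\ell=1+10\diam B_0$. Give $\R^d\times\Sph$ the metric $|x-x'|+2\bar\ell\dist_{\Sph}(v,v')$. Let $\mathcal N_j$ be an $r_j/4$-net, of cardinality at most $Cr_j^{-2d}$, of the points with $\dist(x,B_0)\le\bar\ell$. Trajectories starting elsewhere do not meet $B_0$ before time $\bar\ell$. Let $\Theta_j$ be the least constant such that
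\begin{align}
\|\nabla^m\phi_j\|_\infty&\le\Theta_j\,r_j^{\mu-m}&&(0\le m\le4),\label{eq:sup}\\
\Big|\int_0^t\nabla^m\phi_j\big(x^j(t';q)+z\big)\,dt'\Big|&\le\Theta_j\sqrt t\;r_j^{\mu+1/2-m}&&(0\le m\le3).\label{eq:avg}
\end{align}
Here \eqref{eq:avg} is required for all $z\in\R^d$, all $q\in\mathcal N_j$, and all $t\le\bar\ell$ such that $|v^j-v^j(0)|\le1$ on $[0,t]$. Note that $x^j$ is independent of $\phi_j$. Put $\Theta=\|\bar s\|_{C^2}+\sup_j\Theta_j$.

For a path $\xi$ of length $|\xi|$, let $C_\xi$ be the least constant such that the length of $\xi$ inside every ball is at most $C_\xi$ times the radius. For a geodesic, $C_\xi\le2\max s/\min s$. The next lemma is proved in Appendix \ref{app:gauss}.

\begin{lem}\label{lem:gauss}
For a deterministic path $\xi$ and a deterministic bounded weight $w$,
\begin{equation}\label{eq:var}
\Var\int_\xi w\,\partial^\beta\phi_j\le C_\beta\,\kappa^2C_\xi\|w\|_\infty^2|\xi|\,r_j^{2H-2|\beta|}.
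\end{equation}
The variable $S$ has a Gaussian tail. For all $p\ge1$ and $c>0$, we have $\EE\sup_j\Theta_j^p\le C_p\kappa^p$ and $\PP(\sup_j\Theta_j\le c)>0$.
\end{lem}

\begin{lem}\label{lem:ray}
There is a deterministic $c_0>0$ with the following property. Let $0<\ell\le\bar\ell$ and $k\in\{1,2,\dots,\infty\}$ satisfy
\begin{equation}\label{eq:small}
\Theta\sum_{j<k}\big(\ell^{3/2}r_j^{\mu-3/2}+\ell\,r_j^{\mu-1}\big)\le c_0 .
\end{equation}
Let $n\le k$ be finite and let $0<|y-x|\le\ell/4$.
\begin{itemize}
\item[(a)] If $j<n<j+1$, then $|\partial_nv^n(t;q)|\le C\Theta\sqrt\ell\,r_j^{\mu-1/2}$ for all $t\le\ell$ and all $q$.
\item[(b)] The geodesic of $\phi_{<n}$ from $x$ to $y$ is unique and has length at most $2|y-x|$. Its terminal direction $\mathbf v_n$ satisfies $|\nabla_y\mathbf v_n|\le C/|y-x|$. Moreover, $\nabla_yD_n=e^{\phi_{<n}(y)}\mathbf v_n$ and $|\nabla_y^2D_n|\le Ce^S/|y-x|$.
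\item[(c)] For $j<k$, we have $|D_{j+1}(x,y)-D_j(x,y)|\le Ce^S\Theta\sqrt\ell\,r_j^{\mu+1/2}$.
\end{itemize}
\end{lem}

\begin{proof}
All times are in $[0,\ell]$. By \eqref{eq:sup} and \eqref{eq:small}, $\ell\|\nabla\phi_{<n}\|_\infty\le Cc_0$. So $v$ and $\phi_{<n}(x)$ have total variation at most $Cc_0$ along any trajectory. We shall prove that every trajectory of $\phi_{<n}$ satisfies
\begin{equation}\label{eq:Pj}
\Big|\int_0^t\nabla^m\phi_j(x^n)\,dt'\Big|\le2\Theta\sqrt\ell\,r_j^{\mu+1/2-m}\qquad(j<n,\ m\le2).
\end{equation}
By integration by parts, a bounded factor of bounded variation, such as $P(v)$, may be inserted in this integral at the cost of a constant.

\emph{The linearized equation.} Suppose that \eqref{eq:Pj} holds along a trajectory. Then $G(t)=\int_0^tP(v)\nabla^2\phi_{<n}(x)\,dt'$ satisfies $|G|\le Cc_0/\ell$. The linearization of \eqref{eq:ray}, with a forcing term $\dot F$ and $F(0)=0$, reads
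\[
\dot X=V,\qquad \dot V=\dot GX+bV+\dot F,\qquad |b|\le Cc_0/\ell .
\]
Hence $V(t)-V(0)=G(t)X(t)+\int_0^t(b-G)V\,dt'+F(t)$. For small $c_0$ this gives
\begin{equation}\label{eq:lin}
\sup|V-V(0)|\le Cc_0\big(|X(0)|/\ell+|V(0)|\big)+2\sup|F| .
\end{equation}
The derivative in $n$ corresponds to $X(0)=V(0)=0$ and $\dot F=P(v)\nabla\phi_{\lfloor n\rfloor}$. So (a) holds for this trajectory.

\emph{Proof of \eqref{eq:Pj}.} Assume it for $n\le i$, where $i<k$ is an integer. For $i=0$ the assumption is void. Fix $q$ and choose $q_j\in\mathcal N_j$ nearest to $q$. For $j\le i$, \eqref{eq:lin} gives $\ell\sup|v^j(\cdot;q)-v^j(\cdot;q_j)|\le r_j/4$. For $n\in[i,i+1]$, put
\[
M(n)=\max_{j\le i}\ r_j^{-1}\ell\sup|v^n(\cdot;q)-v^j(\cdot;q_j)| .
\]
Let $J(t,z)$ be the integral in \eqref{eq:avg} for $q_j$, and let $z(t)=x^n(t;q)-x^j(t;q_j)$. The chain rule gives
\[
\int_0^t\nabla^m\phi_j(x^n)\,dt'=J(t,z(t))-\int_0^t\nabla_zJ(t',z(t'))\,\dot z(t')\,dt' .
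\]
If $M(n)\le1$, then $\int|\dot z|\le r_j$, and \eqref{eq:avg} yields \eqref{eq:Pj} for $x^n(\cdot;q)$. Conversely, suppose that $M\le1$ on the possibly empty interval $[i,n)$. Integrating (a) from $j$ to $n$ gives
\[
\ell\sup|v^n(\cdot;q)-v^j(\cdot;q)|\le C\Theta\ell^{3/2}\sum_{j\le j'<k}r_{j'}^{\mu-1/2}\le Cc_0r_j ,
\]
so $M(n)\le1/2$. By continuity, $M\le1/2$ on $[i,i+1]$. This proves \eqref{eq:Pj} and (a).

\emph{Proof of (b) and (c).} Consider the map $w\mapsto x^n(|w|;x,w/|w|)$ on $0<|w|\le\ell$. By \eqref{eq:lin}, its derivative differs from the identity by at most $Cc_0$. It is therefore injective, and its inverse has derivative of norm at most $2$. The terminal direction has $w$-derivative at most $C/|w|$. Since $\phi_{<n}$ oscillates by at most $Cc_0$ on $B(x,\ell)$, any geodesic from $x$ to $y$ has length at most $2|y-x|$. These facts and the first variation formula prove (b). Finally, for $j<n<j+1$, the derivative $\partial_nD_n(x,y)$ is the integral of $e^{\phi_{<n}}\phi_j$ along the geodesic. So (c) follows from \eqref{eq:Pj} with $m=0$.
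\end{proof}

\section{Recovery of the slowness above the threshold}\label{sec:smooth}
Let $3/2<\mu<\nu$. On the event $\Theta<\infty$, which has probability one, $\phi_{<n}\to\phi$ in $C^1$, and \eqref{eq:small} holds with $k=\infty$ for some $\ell>0$.

\begin{prop}\label{prop:flow}
On this event there is a continuous flow $\Psi_t$ of solutions of the ray equation for $\phi$ on $\R^d\times\Sph$. It preserves $s^{d-1}dx\,dv$, and every geodesic is the projection of an orbit segment. If $0<|y-x|<\ell/8$, the geodesic from $x$ to $y$ is unique and $D(x,\cdot)$ is $C^1$ near $y$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:ray}(a) and time reversal, the flows of \eqref{eq:ray} converge uniformly for $|t|\le\ell$. By composition, they converge locally uniformly for all $t$. Call the limit $\Psi_t$. The spherical divergence of $v\mapsto P(v)p$ is $-(d-1)v\cdot p$. Hence the $n$th flow preserves $e^{(d-1)\phi_{<n}}dx\,dv$, and invariance passes to the limit.

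By Lemma \ref{lem:ray}(b) and the Arzel\`a--Ascoli theorem, $D(x,\cdot)$ is $C^1$ on the punctured ball of radius $\ell/4$. Its gradient is $s\mathbf v$, where $\mathbf v$ is a locally Lipschitz unit vector field. As in that lemma, a geodesic $\xi$ from $x$ to $y$ has length at most $2|y-x|$, so it stays in this ball. Along it $\frac{d}{dt}D(x,\xi)=s(\xi)$, which forces $\dot\xi=\mathbf v(\xi)$. Solving backwards from $y$ shows that $\xi$ is unique. It is therefore the limit of the geodesics of $\phi_{<n}$, and so comes from an orbit. Longer geodesics are covered by overlapping short ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
(a) Let $s$ have $\Theta<\infty$ and simple data. We first show that every maximal orbit segment in $X=\Omega\times\Sph$ is a first-arrival ray.

Let $\xi$ be a first-arrival ray from $a$ to $b\ne a$. By (S1), it meets $\partial\Omega$ only at its ends, so it is an orbit segment. Let $v$ be its initial direction. Join a nearby point $a'\in\partial\Omega$ by a line segment to $\xi(M|a'-a|)$. Letting $a'\to a$ and then $M\to\infty$ gives
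\[
T(a',b)\le T(a,b)-s(a)\,v\cdot(a'-a)+o(|a'-a|).
\]
By (S2), this determines the tangential part of $v$. It then determines $v$, which is a unit vector that does not point outwards. So $\xi$ is unique, and by compactness it depends continuously on $(a,b)$.

Map $(a,b,t)$, with $a\ne b$ and $0<t<1$, to the position and direction of this ray at the fraction $t$ of its length. This is a continuous injection into $X$ from a manifold of the same dimension. Its image is open by invariance of domain. The image is also closed in $X$, because a limit of first-arrival rays that contains an interior point is a first-arrival ray with distinct ends. Since $X$ is connected, the map is onto.

For $q\in X$, let $I(q)$ be the maximal interval around $0$ on which $\Psi_tq\in X$. Put $dm=s^{d-1}dx\,dv$. The map $(q,t)\mapsto(\Psi_tq,-t)$ preserves the set $\{t\in I(q)\}$, the measure $dm\,dt$ and the length $|I(q)|$. Thus, for bounded continuous $F$,
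\[
\int_XF\,dm=\int_X\frac1{|I(q)|}\int_{I(q)}F(\Psi_tq)\,dt\,dm(q).
\]
Let $s'$ be another realization with $\Theta<\infty$ and the same data. The integral of $s'-s$ along any first-arrival ray of $s$ is nonnegative. Hence $\int_\Omega(s'-s)s^{d-1}\ge0$. Exchanging $s$ and $s'$ and adding, we get
\[
\int_\Omega(s'-s)\big((s')^{d-1}-s^{d-1}\big)\le0,
\]
so $s'=s$ on $\bar\Omega$. Almost surely, the conditional law of $u$ given $\DD$ is carried by realizations with $\Theta<\infty$ and data $\DD$. This proves consistency.

(b) If $\Theta$ is below a deterministic constant, we may take $\ell=\bar\ell$. Geodesics between points of $\bar\Omega$ then stay in a fixed bounded set and have curvature at most $C\Theta$. After decreasing the constant, $\varrho$ is strictly convex along them, so they lie in $\Omega$ apart from their ends. Hence $T=D$ on $\bar\Omega\times\bar\Omega$ and (S1) holds. Proposition \ref{prop:flow} gives (S2), and Lemma \ref{lem:gauss} gives the probability bounds.
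\end{proof}

\section{Confluence of rays below the threshold}\label{sec:rough}
In this section $0<\nu<3/2$. Paths are now parametrized by travel time, and we write $\xi_t$ for $\xi(t)$.

\begin{thm}\label{thm:confl}
Almost surely, the following holds for every geodesic $\xi$ contained in $\Omega$ and every compact subarc that does not contain its endpoints. There is $c>0$ such that every geodesic passing within distance $c$ of all points of $\xi$ contains this subarc.
\end{thm}

\subsection{Scales and preliminary estimates}
Fix a compact $K\subset\Omega$ and let $\rho$ be a small parameter. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(\rho^M)$ for every $M$. We write $X\prec Y$ if, for every $c>0$, w.o.p.\ $X\le\rho^{-c}Y$. When $X$ and $Y$ depend on points or paths, this must hold for all of them simultaneously. We write $X=O_\prec(Y)$ for $|X|\prec Y$, and $X\ll Y$ if $X/Y$ is bounded by a positive power of $\rho$. Events asserting the existence of paths are analytic, hence measurable for the completed measure.

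A random variable with all moments is $\prec1$. Put $\Lambda=\exp(|\log\rho|^{2/3})$. Then $\Lambda\prec1$, and w.o.p.
\begin{equation}\label{eq:Lambda}
\Lambda^{-1}\le s\le\Lambda .
\end{equation}
To a transversal distance $R$ we attach a length and a travel time,
\[
\ell(R)=R^{1-2\nu/3},\qquad E(R)=R^{1+2\nu/3}=R^2/\ell(R)=R^H\sqrt{\ell(R)} .
\]
Let $\delta=\min(2\nu/3,\,1-2\nu/3)/(100d)$ and $A=\rho^{-\delta}$. Define
\begin{gather*}
\eps=E(\rho),\qquad L=A^{-8d},\qquad r=A^{-3}\rho,\\
R_1=A^4\rho,\qquad\lambda_1=A^{-2}L,\qquad R_2=A^{4d+4}\rho,\qquad\lambda_2=A^{-4d-2}L .
\end{gather*}
The next scale is $\rho'=\rho/A=\rho^{1+\delta}$, with parameters $\eps'=E(\rho')$ and $L'=L^{1+\delta}$. Finally, put
\[
n=\lceil A^{8d}\rceil,\qquad h=\frac{L'}{12(n+2)},\qquad\beta=A^{-4d}r^H\sqrt h .
\]
Our choice of $\delta$ gives $\ell(R_2)\le A^{-94d}$, $E(R_2)\le A^{-32d}r^H$ and $h\ge cA^{-16d-1}$. Thus
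\begin{equation}\label{eq:scales}
L/A\le L'\ll L,\qquad\eps\ll r,\qquad R_2\ll\ell(R_2)\ll\min(h,\lambda_2/A),\qquad E(R_2)\ll\beta .
\end{equation}

\begin{lem}\label{lem:approx}
(a) For $r_k\ge\rho^2$ and all $x,y$,
\[
|D(x,y)-D_k(x,y)|\prec E(r_k)+r_k^{4\nu/3}|x-y| .
\]
(b) Let $R\in\{r,R_2\}$ and $\ell=\ell(R)$. Whenever $D(w,x)=\ell$, there is a vector $p$ such that
\[
D(w,x+z)=\ell+p\cdot z+O_\prec\big(E(R)+|z|^2/\ell\big)\qquad\text{for }|z|\le\ell/(2\Lambda).
\]
The vector may depend on the exponent $c$ in the definition of $\prec$.
\end{lem}

\begin{proof}
Condition \eqref{eq:small} holds for $\ell_k=c_1(1+\Theta)^{-1}r_k^{1-2\mu/3}$ if $c_1$ is small. Cut a geodesic for $D_k$, or for $D_{k+1}$, into pieces of length at most $\ell_{k+1}/4$, and apply Lemma \ref{lem:ray}(c) to each piece. This gives
\[
|D_{k+1}(x,y)-D_k(x,y)|\le Ce^{3S}(1+\Theta)^2\big(r_k^{1+2\mu/3}+r_k^{4\mu/3}|x-y|\big).
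\]
Summing over the levels from $k$ on proves (a), since $\mu<\nu$ is arbitrary.

For (b), take a small $c>0$ and choose $k$ with $r_k$ comparable to $R^{1-c}$. If $\mu$ is close enough to $\nu$, then w.o.p.\ $2\Lambda\ell\le\ell_k/4$. By \eqref{eq:Lambda}, $\ell/(2\Lambda)\le|x+z-w|\le2\Lambda\ell$. Expand $D_k(w,\cdot)$ at $x$ using Lemma \ref{lem:ray}(b), and apply (a).
\end{proof}

The next lemma bounds the cost of switching between two geodesics at a point where they are close.

\begin{lem}\label{lem:switch}
Let $R\in\{r,R_2\}$ and $\ell=\ell(R)$. Let $\xi,\eta$ be geodesics on $[t-\ell,t+\ell]$ with $|\xi_t-\eta_t|\le\Lambda^3R$. Suppose that some function $F$, which is $1$-Lipschitz for $D$, satisfies $|F(\xi_{t'})-t'|\le\eps$ and $|F(\eta_{t'})-t'|\le\eps$ on this interval. Then, for either sign,
\[
D(\xi_t,\eta_{t\pm\ell})+D(\eta_t,\xi_{t\pm\ell})-2\ell\prec E(R)+\sqrt{\eps E(R)} .
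\]
\end{lem}

\begin{proof}
Put $x=\xi_t$, $z_0=\eta_t-\xi_t$ and $E'=\eps+E(R)$. Let $p_\pm$ be the vectors of Lemma \ref{lem:approx}(b) for $w=\xi_{t\pm\ell}$ at $\xi_t$, and let $p'_\pm$ be those for $w=\eta_{t\pm\ell}$ at $\eta_t$. Write $\mathcal O$ for any term that is $O_\prec(E'+|z|^2/\ell)$. The Lipschitz property gives
\[
-p_+\cdot z+\mathcal O\le F(x+z)-t\le p_-\cdot z+\mathcal O .
\]
Using both $z$ and $-z$, we find $(p_++p_-)\cdot z=\mathcal O$. Hence $F(x+z)=t\mp p_\pm\cdot z+\mathcal O$. Since $|z_0|^2/\ell\prec E(R)$, the same argument for $\eta$ gives $F(x+z)=t\mp p'_\pm\cdot(z-z_0)+\mathcal O$.

Compare the two resulting expressions for $F(x+z)-F(x)$ when $|z|=\sqrt{E'\ell}\ll\ell$. This yields $|p_\pm-p'_\pm|\prec\sqrt{E'/\ell}$. By Lemma \ref{lem:approx}(b), the quantity to be bounded equals $(p_\pm-p'_\pm)\cdot z_0+O_\prec(E(R))$. Since $R/\sqrt\ell=\sqrt{E(R)}$, the result follows.
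\end{proof}

For concentration we use the rotation argument of Maurey and Pisier \cite{Pisier}.

\begin{lem}\label{lem:conc}
Let $\phi^\theta$, $0\le\theta\le\pi/2$, be a $C^1$ family of fields, each with the law of $\phi$, and with distances $D^\theta$. Suppose that $\dot\phi^\theta=\partial_\theta\phi^\theta$ is centred Gaussian and independent of $\phi^\theta$. Suppose also that $\Var\int_\xi w\dot\phi^\theta\le\sigma^2C_\xi\|w\|_\infty^2|\xi|$ for deterministic $\xi$ and $w$, where $\sigma\le1$. Then, for each $\theta$ and all $x,y\in\bar\Omega$,
\[
|D^\theta(x,y)-D^0(x,y)|\prec\theta\sigma\sqrt{|x-y|}+\rho^{10}.
\]
\end{lem}

\begin{proof}
The map $\theta\mapsto D^\theta(x,y)$ is Lipschitz. Where it is differentiable, its derivative is $\int_\xi e^{\phi^\theta}\dot\phi^\theta$ for any geodesic $\xi$ of $\phi^\theta$. Conditioning on $\phi^\theta$ shows that this derivative has $L^p$ norm at most $C_p\sigma\sqrt{|x-y|}$. Integrate in $\theta$, apply Markov's inequality on a grid of mesh $\rho^{20}$, and extend to all $x,y$ by \eqref{eq:Lambda}.
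\end{proof}

We shall also use a consequence of \eqref{eq:jack}. If $f\in C_c^\infty(\Omega)$ satisfies $\|f\|_{H^m}\le C_mR^{-m}y$ for all $m$, with $R\le1$, then
\begin{equation}\label{eq:CM}
\sum_j\min(1,R/r_j)^{-2H}\sum_{i\in I_j}a_i(f)^2\le CR^{-2\alpha}y^2 .
\end{equation}
To see this, take $m=0$ when $r_j\ge R$, recalling that $\alpha>H$, and take $m>\alpha$ otherwise. From now on, $\chi\ge0$ is a fixed smooth function equal to one on $B(0,1/4)$ and supported in $B(0,1/2)$.

\subsection{Stability of most arcs of every geodesic}
An arc $\xi|_J$ of a geodesic is \emph{stable} if every path $\eta$ with the same endpoints and with $\TT(\eta)\le|J|+\eps$ satisfies
\[
\big|\{t\in J:\dist(\xi_t,\eta)\ge R_i\}\big|\le\lambda_i,\qquad i=1,2 .
\]

\begin{prop}\label{prop:stable}
Let $N=\lceil1/(AL)\rceil$. W.o.p., no geodesic contained in $K$ has $2N$ disjoint unstable arcs.
\end{prop}

The reason is that many nearly optimal alternatives would let a slight resampling of the field lower the travel time by more than concentration permits.

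\begin{proof}
It suffices to exclude $N$ disjoint arcs that violate the condition for one pair $(R,\lambda)=(R_i,\lambda_i)$. For both pairs, $N\sqrt\lambda\ge A^2$ and $N\lambda E(R)\ge A\eps$. Define $\theta$ and $W$ by
\[
\theta R^H\sqrt\lambda=A^{1/2}\eps,\qquad W=N\theta R^H\sqrt\lambda .
\]
Then $\theta\le(A\ell(R)/\lambda)^{1/2}\ll1$ and $N\eps\le E(R)/\ell(R)=R^{4\nu/3}$. Moreover,
\begin{equation}\label{eq:ratios}
N\eps=A^{-1/2}W,\qquad\theta R^H\le A^{-2}W,\qquad\theta^2R^{4\nu/3}\le A^{-1/2}W .
\end{equation}
Let $(\phi_j')$ be an independent copy of $(\phi_j)$ and let $w_j=\min(1,R/r_j)^H$. Put
\[
\zeta=\sum_j\sin(\theta w_j)\phi_j',\qquad\phi^\theta=\bar s+\sum_j\cos(\theta w_j)\phi_j+\zeta .
\]
Since $\sum_jw_j^2r_j^{2H}\prec R^{2H}$, estimate \eqref{eq:var} and Lemma \ref{lem:conc} give
\begin{equation}\label{eq:st1}
|D^\theta(a,b)-D(a,b)|\prec\theta R^H\qquad(a,b\in K).
\end{equation}

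\emph{The loss from shrinking the old field.} Let $\eta$ join $a,b\in K$, with $\TT(\eta)\le D(a,b)+N\eps$. We claim that its travel time for $\phi^\theta$ satisfies
\begin{equation}\label{eq:st2}
\TT^\theta(\eta)-\TT(\eta)-\int_\eta s\zeta\prec\theta^2R^{4\nu/3}.
\end{equation}
The field $\phi+\phi_j$ satisfies \eqref{eq:bern} with doubled constants and has the same truncation $\phi_{<j}$ as $\phi$. For $r_j\ge\rho^2$, Lemma \ref{lem:approx}(a) therefore shows that the two distances from $a$ to $b$ differ by $O_\prec(r_j^{4\nu/3})$. Using $\eta$ as a competitor for $\phi+\phi_j$ gives
\[
D(a,b)\le\TT(\eta)+\int_\eta s\phi_j+O_\prec\big(r_j^{4\nu/3}+r_j^{2\nu}\big).
\]
Thus $-\int_\eta s\phi_j\prec r_j^{4\nu/3}+R^{4\nu/3}$ for these $O(|\log\rho|)$ values of $j$. For the remaining $j$, the sum of $\|\phi_j\|_\infty$ is $\prec\rho^{2\nu}$. As $0\le1-\cos(\theta w_j)\le\theta^2w_j^2$, we obtain
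\[
\int_\eta s\,(\phi^\theta-\phi-\zeta)\prec\theta^2R^{4\nu/3}.
\]
Also $\|\phi^\theta-\phi\|_\infty^2\prec\theta^2R^{2\nu}$. Expanding the exponential proves \eqref{eq:st2}.

Let $\mathcal E$ be the event that \eqref{eq:st1} and \eqref{eq:st2} hold with $\prec$ replaced by $\le A^{1/4}$ times the right side. It has overwhelming probability.

\emph{The gain from the new field.} Fix a realization of $\phi$ that satisfies \eqref{eq:Lambda}. Suppose that a geodesic $\xi\subset K$ from $a$ to $b$ has disjoint violating arcs $J_1,\dots,J_N$, with alternative paths $\eta^1,\dots,\eta^N$. Given $(\phi_j)$, the variables
\[
Z_l=\int_{\xi|_{J_l}}s\zeta-\int_{\eta^l}s\zeta
\]
are centred Gaussian. To bound their variance from below, take a maximal $R$-separated set $x_1,\dots,x_M$ among the points of $\xi|_{J_l}$ at distance at least $R$ from $\eta^l$. Then $M\ge\lambda/(2\Lambda R)$. The function $f=\sum_k\chi((\cdot-x_k)/R)$ vanishes on $\eta^l$, and $\int_{\xi|_{J_l}}sf\ge MR/(4\Lambda)$. Expand $f=\sum_ia_i(f)\psi_i$. The Cauchy--Schwarz inequality and \eqref{eq:CM}, with $y^2=MR^d$, give
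\[
\Var Z_l\ge c\,\theta^2\,\frac{(MR/\Lambda)^2}{MR^{-2\nu}}\ge c\,\Lambda^{-3}\theta^2R^{2H}\lambda .
\]

Each $Z_l$ exceeds its standard deviation with probability greater than $0.15$. So, with probability at least $0.05$, at least $N/10$ of them do. By \eqref{eq:var}, $\int_\xi s\zeta\le A\theta R^H$ with probability tending to one. Both events thus occur with conditional probability at least $1/30$.

When they occur, replace $\xi|_{J_l}$ by $\eta^l$ for each $l$ such that $Z_l$ exceeds its standard deviation. If $\mathcal E$ also holds, then \eqref{eq:ratios} and \eqref{eq:st2}, applied to the resulting path, give
\[
D^\theta(a,b)-D(a,b)\le\big(-c\Lambda^{-3/2}+3A^{-1/4}\big)W .
\]
For small $\rho$ this contradicts \eqref{eq:st1}. The probability of the realizations under consideration is therefore at most $30\,\PP(\mathcal E^c)$.
\end{proof}

\subsection{Absence of long parallel detours}
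Let $\xi$ be a geodesic whose time interval contains $t_j=t_0+jh$ for $0\le j\le n$. Put $x_j=\xi_{t_j}$. A \emph{detour} of the block $[t_j,t_{j+1}]$ is a path $\eta$ at distance more than $r$ from $\xi$, whose endpoints $y,z$ satisfy $|y-x_j|,\,|z-x_{j+1}|\le2\Lambda\ell(R_2)$ and
\begin{equation}\label{eq:detour}
D(x_j,y)+\TT(\eta)+D(z,x_{j+1})\le h+\beta .
\end{equation}
Let $U_j$ be the $\Lambda^3R_1$-neighbourhood of $\xi([t_j,t_{j+1}])$. The detour is \emph{close} if its Euclidean length inside $U_j$ is at least $h/(4\Lambda)$. Call $(\xi,t_0)$ \emph{bypassed} if at most $A^{-4d}n$ of the $n$ blocks have no detour and at least $n/2$ have a close detour.

\begin{prop}\label{prop:detour}
W.o.p., the following holds for all $a,b\in\rho^{10}\Z^d$ within distance $\rho$ of $K$ and with $D(a,b)\le L$. If $\xi$ is the geodesic from $a$ to $b$, started at time $0$, then $(\xi,t_0)$ is not bypassed for any $t_0\in\rho\N$.
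\end{prop}

\begin{proof}
By a union bound, we may fix $a$, $b$ and $t_0$. By Lemma \ref{lem:unique}(a), we may assume that the geodesic is unique.

\emph{Local independent variables.} Let $Q$ range over the points of a cubic lattice of spacing $r/(4\sqrt d)$ in a fixed compact neighbourhood of $K$ inside $\Omega$. Put $\chi_Q=c_2r^\nu\chi((\cdot-Q)/r)$. By \eqref{eq:CM}, the operator $\mathsf Bg=\kappa^{-1}a(\sum_Qg_Q\chi_Q)$ has norm at most one if $c_2$ is small. Take an independent standard Gaussian vector $g_0$ and set $g=\mathsf B^*u+(I-\mathsf B^*\mathsf B)^{1/2}g_0$. Then $g$ is standard Gaussian and independent of $u-\mathsf Bg$. Thus
\[
\phi=\phi^\circ+\sum_Qg_Q\chi_Q,\qquad\text{with $\phi^\circ$ independent of $g$.}
\]
Let $g',g''$ be independent copies of $g$. A superscript indicates which vector is used together with $\phi^\circ$. Applying Lemma \ref{lem:conc} to $g\cos\theta+g'\sin\theta$, with $\sigma=Cr^H$, and likewise to $g''$, we get
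\begin{equation}\label{eq:conc}
|D^{g'}(x,y)-D^g(x,y)|+|D^{g''}(x,y)-D^g(x,y)|\prec r^H\sqrt{|x-y|}+\rho^{10}.
\end{equation}

For a parametrized path $\xi$, let $\mathcal B(\xi)$ be the set of vectors $\tilde g$ for which $(\xi,t_0)$ is bypassed when \eqref{eq:detour} is replaced by
\[
D^{g''}(x_j,y)+\TT^{\tilde g}(\eta)+D^{g''}(z,x_{j+1})\le h+2\beta .
\]
Let $\xi^g$ be the geodesic for $g$. Set $\mathcal B(\xi^g)=\emptyset$ unless it is unique and has duration between $t_n$ and $L$. Since $r^H\sqrt{\ell(R_2)}\ll\beta$, estimate \eqref{eq:conc} reduces the proposition to showing that w.o.p.\ $g\notin\mathcal B(\xi^g)$.

\emph{Comparison with independent variables.} Harris' inequality \cite{Harris} states that an increasing and a decreasing event are nonpositively correlated under a product measure. As in \cite{DEP}, we use it to remove the conditioning on the geodesic. We claim that
\begin{equation}\label{eq:harris}
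\PP\big(g\in\mathcal B(\xi^g)\big)\le\PP\big(g'\in\mathcal B(\xi^g)\big).
\end{equation}
Fix $\phi^\circ$, $g''$, a set $\tau$ of lattice points, and the coordinates $g_\tau$. Let $\mathcal U$ be the set of $g_{\tau^c}$ for which the geodesic is unique and meets the support of $\chi_Q$ exactly when $Q\in\tau$.

Raising the slowness away from a unique geodesic leaves it the unique geodesic, so $\mathcal U$ is increasing. Taking the coordinatewise maximum of two elements shows that the parametrized geodesic $\xi$ is the same throughout $\mathcal U$. A detour misses the supports indexed by $\tau$, since they have diameter at most $r$. So $\mathcal B(\xi)$ is a decreasing event that depends only on the coordinates in $\tau^c$. Apply Harris' inequality to $\mathcal U$ and $\mathcal B(\xi)$, integrate, and sum over $\tau$. This proves \eqref{eq:harris}.

\emph{Consequences of $g'\in\mathcal B(\xi^g)$.} Assume this event, together with \eqref{eq:conc} and with \eqref{eq:Lambda} for $g$ and $g'$. Complete each detour by $g'$-geodesics at its ends. This gives a path from $x_j$ to $x_{j+1}$ with $\TT^{g'}\le h+3\beta$.

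Put $Y_j=D^{g'}(x_j,x_{j+1})-h$. Then $Y_j\le3\beta$ for all but $A^{-4d}n$ indices. For all indices, \eqref{eq:conc} gives $|Y_j|\prec A^{4d}\beta$. Hence $\sum_jY_j^+\prec n\beta$. By the triangle inequality and \eqref{eq:conc},
\[
-\sum_jY_j\le D^g(x_0,x_n)-D^{g'}(x_0,x_n)\prec r^H\sqrt{nh}\le n\beta .
\]
So $\sum_j|Y_j|\prec n\beta$, and $Y_j\ge-A\beta$ for all but $n/10$ indices.

Let $V_j=B(x_j,2\Lambda h)$, and let $\mathcal E_j$ be the event that
\begin{itemize}
\item[(i)] $s^{g'}\ge1/\Lambda$ on $V_j$;
\item[(ii)] every path in $V_j$ from $x_j$ to $x_{j+1}$ has $\TT^{g'}\ge h-A\beta$;
\item[(iii)] some such path, of length at least $h/(4\Lambda)$ inside $U_j$, has $\TT^{g'}\le h+3\beta$.
\end{itemize}
We have shown that at least $2n/5$ of the $\mathcal E_j$ occur.

\emph{These events are unlikely.} Condition on $\phi^\circ$ and $g$, subject to \eqref{eq:Lambda}. The sets $U_j$ and $V_j$ are now fixed, and $g'$ is standard Gaussian. The number $M$ of functions $\chi_Q$ whose support meets $U_j$ is at most $\Lambda^ChR_1^{d-1}r^{-d}$. Let $v$ be the unit vector equal to $M^{-1/2}$ at these $Q$ and zero elsewhere.

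Suppose that $g'$ and $g'+tv$ both belong to $\mathcal E_j$, with $t>0$. Take the path in (iii) for $g'+tv$, and apply (i) and (ii) for $g'$ to it. This gives
\[
t\,c_2r^\nu M^{-1/2}\frac{h}{4\Lambda^2}\le(A+3)\beta .
\]
So $\mathcal E_j$ meets each line parallel to $v$ in a set of diameter at most
\[
\Lambda^CA^{1-4d}(R_1/r)^{(d-1)/2}=\Lambda^CA^{1-4d+7(d-1)/2}\ll1 .
\]
The conditional probability of $\mathcal E_j$ therefore tends to zero, uniformly.

Since $|x_j-x_{j'}|\ge|j-j'|h/\Lambda$, the events in one residue class modulo $\lceil5\Lambda^2\rceil$ depend on disjoint coordinates of $g'$. By Hoeffding's inequality in each class, the probability that $2n/5$ of the events occur is at most $C\Lambda^2\exp(-cn/\Lambda^2)$. This is smaller than every power of $\rho$, and \eqref{eq:harris} completes the proof.
\end{proof}

\subsection{Iteration over the scales}
Let $\xi\subset K$ be a geodesic defined on $[-L,L]$. Call a path from $\xi_{-L}$ to $\xi_L$, started at time $-L$, \emph{admissible} if its travel time is at most $2L+\eps$. A geodesic $\xi'$ is \emph{$\rho$-tied} to $\xi$ at time $0$ if some admissible path follows an arc of $\xi'$ during $[-L/2,L/2]$.

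\begin{prop}\label{prop:iterate}
W.o.p., the following holds for all such $\xi$ and $\xi'$. If $\xi|_{[-L,L]}$ is stable and $\xi'$ is $\rho$-tied to $\xi$ at time $0$, then $\xi'$ is $\rho'$-tied to $\xi$ at time $0$.
\end{prop}

\begin{proof}
Put $F=D(\xi_{-L},\cdot)-L$. Every admissible path $\eta$ satisfies $|F(\eta_t)-t|\le\eps$. If two admissible paths satisfy $|\eta_t-\tilde\eta_{t'}|\le R$, with $R\ge r$ and $|t|\le L$, then $|t-t'|\le\Lambda R+2\eps$. Hence
\begin{equation}\label{eq:sync}
\dist(\eta_t,\tilde\eta)\le R\quad\Longrightarrow\quad|\eta_t-\tilde\eta_t|\le2\Lambda^2R .
\end{equation}

Let $\eta$ be the admissible path that follows $\xi'$. It is a geodesic on $[-L',L']$. Let $J=[t^-,t^+]\subset[-L',L']$ have length $L'/4$. We claim that
\begin{equation}\label{eq:cross}
D(\xi_{t^-},\eta_{t^+})+D(\eta_{t^-},\xi_{t^+})\le2|J|+\eps'/2 .
\end{equation}
Let $\tilde\xi$ be the geodesic between points of $\rho^{10}\Z^d$ nearest to $\xi_{t^-}$ and $\xi_{t^+}$. Replace $\xi|_J$ by $\tilde\xi$ and two short segments. This adds $O(\Lambda\rho^{10})$ to the travel time, so the result is admissible. We give $\tilde\xi$ the parametrization of that path. By stability and \eqref{eq:sync},
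\[
|\tilde\xi_t-\eta_t|\le4\Lambda^2R_i\quad\text{outside a set $G_i$ of times with }|G_i|\le2\lambda_i\qquad(i=1,2).
\]

Let $J_0$ be the middle third of $J$, which has length $(n+2)h$. Suppose that $\eta|_{J_0}$ stays at distance more than $r$ from $\tilde\xi$. Average $t_0$ over the first subinterval of $J_0$ of length $h$. For some choice, at most $2\lambda_2/h\le CA^{-4d-1}n$ of the times $t_0+jh$, $0\le j\le n$, lie in $G_2$. Increase $t_0$ by at most $\rho$ so that it lies on the time grid of Proposition \ref{prop:detour}. At all the other times $t_j$ we then have $|\tilde\xi_{t_j}-\eta_{t_j}|\le\Lambda^3R_2$.

Consider a block for which this holds at both ends, and put $\ell=\ell(R_2)$. Each distance in Lemma \ref{lem:switch} is at least $\ell-2\eps$, because $F$ is $1$-Lipschitz. So each is at most $\ell+O_\prec(E(R_2))$. By \eqref{eq:scales}, $\eta|_{[t_j+\ell,\,t_{j+1}-\ell]}$ is a detour. It is close unless $G_1$ fills more than half of the block, which happens for at most $4\lambda_1/h\le Cn/A$ blocks. Thus $\tilde\xi$ is bypassed, contrary to Proposition \ref{prop:detour}.

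By \eqref{eq:sync}, there is therefore $t\in J_0$ with $|\eta_t-\tilde\xi_t|\le2\Lambda^2r$. Apply Lemma \ref{lem:switch} at $t$ with $R=r$, and extend to the ends of $J$ by the triangle inequality. The left side of \eqref{eq:cross} exceeds $2|J|$ by at most $O_\prec(\sqrt{\eps E(r)})$. Since
\[
\sqrt{\eps E(r)}=E(A^{-3/2}\rho)\le A^{-1/2}\eps',
\]
this proves \eqref{eq:cross}.

Put $L''=3L'/4$. Adding \eqref{eq:cross} for $J=[-L',-L'']$ and for $J=[L'',L']$ gives
\begin{multline*}
\big[D(\xi_{-L'},\eta_{-L''})+2L''+D(\eta_{L''},\xi_{L'})\big]\\
+\big[D(\eta_{-L'},\xi_{-L''})+2L''+D(\xi_{L''},\eta_{L'})\big]\le4L'+\eps' .
\end{multline*}
The second bracket is at least $D(\eta_{-L'},\eta_{L'})=2L'$. So the first is at most $2L'+\eps'$. It is the travel time of a path from $\xi_{-L'}$ to $\xi_{L'}$ that contains $\eta|_{[-L'',L'']}$. Both distances in it are at least $L'/4-\eps$, hence at most $L'/4+\eps+\eps'$. This path therefore follows $\xi'$ during $[-L'/2,L'/2]$.
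\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:confl}]
Let $\rho_k=2^{-(1+\delta)^k}$, with parameters $A_k$, $L_k$, $\eps_k$. By the Borel--Cantelli lemma, almost surely the conclusions of Propositions \ref{prop:stable} and \ref{prop:iterate} hold for all large $k$. We require this for a sequence of sets $K$ exhausting $\Omega$.

Let $\xi\subset K$ be any geodesic. Consider the times $t$ for which $\xi|_{[t-L_k,t+L_k]}$ is defined and unstable at scale $\rho_k$. A maximal disjoint family of these intervals has at most $C/(A_kL_k)$ members, so such times have outer measure at most $C/A_k$. This is summable. Hence, for almost every $t$, these arcs are stable for all large $k$.

Fix such a $t$ and a sufficiently large $k$. Any geodesic $\xi'$ passing within $\eps_k/(4\max s)$ of both $\xi_{t-L_k}$ and $\xi_{t+L_k}$ is $\rho_k$-tied to $\xi$ at time $t$. By Proposition \ref{prop:iterate}, it is tied at every later scale. Since $L_k\to0$, it passes through $\xi_t$.

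By Lemma \ref{lem:unique}(b), all sufficiently short arcs of $\xi$ are the only geodesics between their endpoints. Choose finitely many times $t$ as above, so that the arcs between consecutive ones are this short and cover the given subarc. A geodesic close enough to $\xi$ passes through all these points. It therefore contains the arcs between them.
\end{proof}

\section{Failure of recovery below the threshold}\label{sec:failure}
\begin{proof}[Proof of Theorem \ref{thm:rough}]
Parametrize first-arrival rays on $[0,1]$ proportionally to travel time. They form a compact set $\mathcal G$ in the uniform norm.

(a) We claim that each $\xi\in\mathcal G$ has a neighbourhood in $\mathcal G$ whose members meet $K$ only inside $\xi$. Otherwise there are $\xi^k\to\xi$ and $t_k\to t$ with $\xi^k(t_k)\in K\setminus\xi$. Then $\xi(t)\in K$, so $\xi$ is not constant and $0<t<1$.

For small $c$ and large $k$, the restrictions of $\xi$ and $\xi^k$ to $[t-2c,t+2c]$ are geodesics contained in $\Omega$. By Theorem \ref{thm:confl}, $\xi^k$ contains $\xi([t-c,t+c])$ for large $k$. The parameters at which $\xi^k$ visits the ends of this arc converge to $t\pm c$. Since $\xi^k$ is injective, $\xi^k(t_k)$ lies on the arc, which is a contradiction. A finite cover of $\mathcal G$ by these neighbourhoods proves (a).

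(b) The union of all first-arrival rays is compact. By (a), its part in $\Omega\setminus\Gamma$ is covered by countably many rectifiable curves. So $O$ is open and has full measure. If $K\subset O$ is compact, then
\[
c'=\min\{T(a,x)+T(x,b)-T(a,b):a,b\in\Gamma,\ x\in K\}>0 .
\]
For the slowness $se^f$, a path from $a$ to $b$ that meets $K$ has travel time at least $e^{-c}(T(a,b)+c')$. This exceeds $T(a,b)$ when $c$ is small. All other paths, including the original minimizers, keep their travel times.

(c) Put $m=\int_Bs$ and let $\hat m$ be any measurable function of $\DD$. Take a countable family of nonzero functions $0\le f\in C_c^\infty(B)$ such that every open subset of $B$ that is not empty contains the support of one of them. Let $\mathcal E_f$ be the event that $f$ is supported in $O$. By (b), one of these events occurs almost surely.

Suppose that $u\in\mathcal E_f$ and $t>0$. Replacing $u$ by $u+ta(f)$ leaves $\DD$ unchanged and strictly increases $m$. So $\mathcal E_f\cap\{m=\hat m(\DD)\}$ meets every line parallel to $a(f)$ in at most one point, and has probability zero. Hence $\PP(m=\hat m(\DD))=0$. Choosing $\hat m$ to be the smallest atom of maximal mass, whenever the conditional law of $m$ has atoms, shows that almost surely it has none.

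Finally, the observations are independent of $s$ given $\DD$. Every estimator therefore satisfies
\[
\PP(|\hat m-m|\le c)\le\EE\sup_{y\in\R}\Pi_\infty(|m-y|\le c).
\]
The right side tends to zero with $c$ by dominated convergence.
\end{proof}

\appendix
\section{Some Gaussian estimates}\label{app:gauss}
\begin{proof}[Proof of Lemma \ref{lem:gauss}]
Let $F=\partial^\beta\sum_{i\in I_j}b_i\psi_i$ with $|b|=1$. Partition $\R^d$ into cubes $Q$ of side $r_j$. The Sobolev inequality on each cube and \eqref{eq:bern} give
\[
\sum_Q\sup_Q|F|^2\le Cr_j^{-d}\sum_{m\le d}r_j^{2m}\|F\|_{H^m}^2\le Cr_j^{2\nu-2|\beta|}.
\]
The length of $\xi$ in each cube is at most $CC_\xi r_j$. Applying the Cauchy--Schwarz inequality to $\int_\xi wF$ and taking the supremum over $b$ proves \eqref{eq:var}.

The same bound gives $\Var\partial^\beta\phi_j(x)\le C\kappa^2r_j^{2\nu-2|\beta|}$. For $p>d$, the embedding of $W^{1,p}$ into $L^\infty$ at scale $r_j$ then yields
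\begin{equation}\label{eq:supmom}
\EE\|\nabla^m\phi_j\|_\infty^p\le C_{p,m}\,\kappa^pr_j^{p(\nu-m)-d}.
\end{equation}
So $S$ is almost surely finite, and it has a Gaussian tail by Fernique's theorem.

Now condition on $\phi_0,\dots,\phi_{j-1}$. The paths in \eqref{eq:avg} become deterministic. They have $C_\xi\le4$, because $v\cdot v(0)\ge1/2$ along them. For $t\le r_j$, \eqref{eq:avg} follows from \eqref{eq:sup}. For $t>r_j$, round $t$ down and round $z$ to grids of mesh $r_j^2$. The error is controlled by \eqref{eq:sup}, and only a bounded range of $z$ matters. There remain at most $Cr_j^{-C}$ centred Gaussian variables, with variances bounded by \eqref{eq:var}. Together with \eqref{eq:supmom}, this gives
\[
\EE\big[\Theta_j^p\mid\phi_0,\dots,\phi_{j-1}\big]\le C_p\,\kappa^pr_j^{p(\nu-\mu)-C},
\]
where $C$ does not depend on $p$. Summing over $j$ for large $p$ proves the moment bound.

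The same estimate provides $j_0$ such that $\sup_{j\ge j_0}\Theta_j\le c$ with conditional probability at least $1/2$, whatever the earlier layers are. For $j<j_0$ we have $\Theta_j\le C_j\|\phi_j\|_{C^4}$. These layers are independent, and a centred Gaussian measure on a separable Banach space charges every ball about the origin. Hence $\PP(\sup_j\Theta_j\le c)>0$.
\end{proof}

\section{Uniqueness of short geodesics}
The following dimension count is in the spirit of Bernard and Contreras \cite{BC}.

\begin{lem}\label{lem:unique}
(a) Fix $a,b\in\Omega$. Almost surely, if a geodesic from $a$ to $b$ is contained in $\Omega$, then it is the only geodesic from $a$ to $b$.

(b) Almost surely, for every geodesic contained in $\Omega$, all its sufficiently short arcs are the only geodesics between their endpoints.
\end{lem}

\begin{proof}
The occupation measure of a path $\xi$ is the measure $f\mapsto\int_\xi sf$ on $\Omega$. Let $\mathcal W(a,b)$ be the span of the differences of occupation measures of geodesics from $a$ to $b$. We show that almost surely $\dim\mathcal W(a,b)\le2d$ for all $a,b\in\Omega$, and that $\mathcal W(a,b)=0$ almost surely for fixed $a,b$.

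Fix a countable subset of $C_c^\infty(\Omega)$ that is dense in $C_0(\Omega)$. If $\dim\mathcal W(a,b)\ge k$, then there are $f=(f_1,\dots,f_k)$ from this subset and geodesics $\xi^0,\dots,\xi^k$ such that the vectors $\int_{\xi^l}sf\in\R^k$ are affinely independent.

Fix $\phi$ and $f$. For $y$ in the unit ball of $\R^k$, let $F(a,b,y)$ be the distance for the field $\phi+y\cdot f$. Call $(a,b,y)$ \emph{singular} if such geodesics exist for this field. In that case the convex hull of the $k+1$ vectors contains a ball $B(p,2c)$ with rational $p$ and $c$. Using the geodesics as competitors, we get
\[
F(a,b,y')\le F(a,b,y)+p\cdot(y'-y)-c|y'-y|\qquad\text{for }|y'-y|\le c',
\]
for some rational $c'>0$. Let $(a',b',y')$ be another singular triple with the same $p,c,c'$ and with $|y-y'|\le c'$. Adding the two inequalities, and using that $F$ is Lipschitz in its endpoints, gives
\[
2c|y-y'|\le C\big(|a-a'|+|b-b'|\big).
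\]
The singular values of $y$ are thus covered by countably many Lipschitz images of subsets of $\R^{2d}$. They form a null set if $k=2d+1$. For fixed $a,b$ they form a countable set, which is null already for $k=1$.

By the Cameron--Martin theorem, the law of $\phi+y\cdot f$ is equivalent to that of $\phi$. Fubini's theorem now gives both claims about $\mathcal W$. A geodesic contained in $\Omega$ shares its occupation measure with no other geodesic between the same endpoints. This proves (a).

For (b), let $\xi\subset\Omega$ be a geodesic from $a$ to $b$, and let $x\in\xi$. The elements of $\mathcal W(a,b)$ supported in the closed ball of radius $c$ about $x$ form a subspace that decreases as $c\to0$. Occupation measures have no atoms, so these subspaces intersect in $\{0\}$. Since the dimension is finite, one of them is already zero. A second geodesic between the ends of a short arc of $\xi$ near $x$ could be substituted into $\xi$, and would produce a nonzero element of that subspace. Compactness of $\xi$ completes the proof.
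\end{proof}

\end{document}
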